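\documentclass{amsart}

\usepackage{amssymb,latexsym}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jY}{\langle Y\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\diag}{\operatorname{diag}}

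\begin{document}
\title[Nowhere regular Yang Mills connections]{Non-removable Singular Sets and Nowhere Regular Solutions of the Yang Mills Equation with Small Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58E15; Secondary 53C07, 35B65}
\keywords{Yang-Mills connection, removable singularity, stationarity, gluing}

\begin{abstract}
A weak limit of smooth Yang-Mills connections in dimension $n$ is admissible: it has finite energy and is smooth off a closed set of finite $(n-4)$-dimensional Hausdorff measure. For $n=4$ such a set is always removable, by Uhlenbeck's theorem. For $n\geq5$, Tao and Tian \cite{TT} removed it when the energy is small and the connection is stationary under diffeomorphisms of the whole domain. Smith and Uhlenbeck \cite{SU} found a simpler proof, which allows a Higgs field, and pointed to the assumption of stationarity as the remaining gap. The partial regularity theorems of Meyer and Rivi\`ere \cite{MR} and of Caniato and Rivi\`ere \cite{CR} for weak solutions make the same assumption.

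We prove that both removability and partial regularity are false without it. For every $n\geq5$ and every compact group with non-abelian Lie algebra, there are admissible solutions of arbitrarily small energy whose non-removable singular set has positive $(n-4)$-dimensional measure. There are also weak solutions of arbitrarily small energy which are not gauge equivalent to a smooth connection on any open set. For the group $Sp(2)$ these can be taken in $W^{1,2}\cap L^4$ on the product bundle. This is the Yang-Mills counterpart of Rivi\`ere's everywhere discontinuous harmonic maps \cite{Ri}. In all of the examples the curvature is bounded in the scale invariant Morrey space.

The proof inserts into a given solution a thin string of instantons next to a thin string of anti-instantons, each of which keeps the other from collapsing. We do not decide whether a limit of smooth solutions can have a non-removable singular set of positive $(n-4)$-dimensional measure.
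\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

Let $\B\subset\R^n$ be a ball, and let $G$ be a compact Lie group with an invariant inner product on its Lie algebra $\mathfrak g$. We study $\mathfrak g$-valued 1-forms $A\in W^{1,1}\cap L^2$ for which the energy
\begin{equation}
\int_{\B}|F_A|^2\,dx,\qquad F_A=dA+A\wedge A,
\end{equation}
is finite. Such a connection is a \emph{weak solution} of the Yang-Mills equation $d_A^*F_A=0$ if
\begin{equation}\label{E:weak}
\int_{\B}\langle F_A,d_A\varphi\rangle\,dx=0
\end{equation}
for all smooth 1-forms $\varphi$ of compact support. By approximation, \eqref{E:weak} then holds for bounded $\varphi\in W^{1,2}$ of compact support, so it is preserved by gauge transformations of class $W^{1,2}$. A point is \emph{regular} if such a gauge transformation makes $A$ smooth near it. The other points form the closed set $\Sing A$ of non-removable singularities. A weak solution is \emph{admissible} \cite{Ti} if $\mathcal H^{n-4}(\Sing A)<\infty$. It is \emph{stationary} if the energy is also critical under compactly supported diffeomorphisms.

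The regularity theory in dimensions $n\ge5$ is built on the Morrey norm
\begin{equation}
\|F\|_{X^2}^2=\sup_{x,r}\ r^{4-n}\int_{\B_r(x)\cap\B}|F|^2\,dx .
\end{equation}
An admissible solution for which this norm is small is regular \cite{TT,SU}. For a stationary solution, Price's monotonicity formula \cite{Pr} turns small energy into small Morrey norm on a smaller ball. Hence a stationary admissible solution of small energy is regular in the interior, and every stationary admissible solution has $\mathcal H^{n-4}(\Sing A)=0$. The same conclusions for other classes of stationary weak solutions are in \cite{MR,CR}. The compactness theorem of \cite{Ti} produces admissible solutions with $F_A$ locally in $X^2$, but it does not assert that they are stationary. This is the difficulty stressed in \cite{SU}, and one would like to know whether stationarity is really needed.

Solutions which are not stationary are easy to find. The cone over a Yang-Mills connection on $S^4$ is one, unless the first moment of the energy density vanishes. Han, Li and Wen \cite{HLW} recently used such cones to show that stationarity can be lost in a weak limit. These examples have a single singular point and a definite amount of energy, so they contradict neither of the conclusions above. Nor do the examples of Y.~Li \cite{Li}, which have bounded energy and an arbitrarily large finite number of singular points. We show that both conclusions fail.

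\medskip
\noindent\textbf{Theorem \ref{T:main}} :\\
\emph{There is an absolute constant $C_0$ with the following property. Let $K$ be a non-empty relatively closed subset of the unit ball of $\R^5$, and let $E>0$. Then there is a weak $SU(2)$ solution $A$ on the ball, lying in $W^{1,p}\cap L^{2p}$ for all $p<2$, such that}
\begin{itemize}
\item[(a)] \emph{$\int|F_A|^2<E$ and $\|F_A\|_{X^2}\le C_0$;}
\item[(b)] \emph{$F_A\notin L^p(O)$ whenever $p>2$ and $O$ is an open set meeting $K$;}
\item[(c)] \emph{$K\subset\Sing A$, and $\Sing A\setminus K$ is discrete.}
\end{itemize}

\medskip
\noindent\textbf{Corollary \ref{C:main}} :\\
\emph{Let $n\geq5$ and let $\mathfrak g$ be non-abelian. On the unit ball of $\R^n$ there are weak solutions of each of the following two kinds, with arbitrarily small energy and with $\|F_A\|_{X^2}\le C(n,G)$:}
\begin{itemize}
\item[(1)] \emph{solutions with no regular point;}
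\item[(2)] \emph{admissible solutions whose singular set is rectifiable and contains an $(n-4)$-dimensional disk through the center.}
\end{itemize}
\medskip

The singular points that we insert carry a second Chern number, but this is not the source of the phenomenon. In Theorem \ref{T:sp2} we obtain the same conclusions for $G=Sp(2)$ with $A\in W^{1,2}\cap L^4$.

Our solutions are not constructed as limits of smooth ones, and the question of whether such a limit satisfies $\mathcal H^{n-4}(\Sing A)=0$ is not settled here. Corollary \ref{C:main} shows that this cannot be deduced from the equation, the Morrey bound, and the size and rectifiability of the singular set.

The plan of inserting singularities one after another, at a summable cost in energy, is due to Rivi\`ere \cite{Ri}, who carried it out for harmonic maps into spheres. He inserts a dipole, that is, two singular points joined by a thin tube of energy, and he keeps it open by minimizing a relaxed energy. The corresponding object here is a \emph{string}: a family of small instantons along a segment, whose size vanishes at the two ends. A short string cannot stay open by itself, since to leading order its size is an affine function. We use two parallel strings, one of instantons and one of anti-instantons. If they have length $1$, size $\eps f_0(t)$ and separation $\sqrt\eps$, then each lies in a field of order one created by the other, and the equation for the size becomes
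\begin{equation}\label{E:profile}
f_0''+12f_0^3=0,\qquad f_0(0)=f_0(1)=0 .
\end{equation}
This has a positive solution. The configuration is a saddle point of the energy, so we find it by gluing.

Section \ref{S:inst} collects formulae for the basic instanton. The interaction of a small instanton with an external field, which we compute there, is classical; see \cite{CDG,Ta} and, for recent work, \cite{WY}. Section \ref{S:pair} defines the approximate solutions and computes their error. We use bispherical coordinates, in which a string tends to an exact conical solution at each end. Section \ref{S:inner} inverts the linearized operator near the strings, modulo the deformations of the instanton on each slice. This slice by slice reduction comes from Brendle's construction \cite{Br} of smooth solutions concentrating on a minimal submanifold. Section \ref{S:outer} treats the rest of the ball. We leave the boundary values free and use unique continuation, so that no nondegeneracy of the given solution is required. This is what permits the iteration. The gluing theorem is in Section \ref{S:glue}, and the main results are in Section \ref{S:app}.

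Appendix \ref{A:ode} solves the system of ordinary differential equations which balances the two strings. Appendix \ref{A:coulomb} contains two standard facts on Coulomb gauges. Appendix \ref{A:sp2} constructs the gauge needed for $Sp(2)$.

\section{Instanton Formulae}\label{S:inst}

We identify $SU(2)$ with the unit quaternions, and its Lie algebra with $\im\HH$ in the Euclidean norm. For 2-forms, $|F|^2=\sum_{i<j}|F_{ij}|^2$. We write $\cR(A)=d_A^*F_A$, and $J_A$ for the linearization of $\cR$ at $A$. The Weitzenb\"ock formula reads
\begin{equation}
L_A:=J_A+d_Ad_A^*=\nabla_A^*\nabla_A+\mathfrak r(F_A),
\end{equation}
where $\mathfrak r(F)$ is a symmetric endomorphism depending linearly on $F$.

Let $Y\in\HH$ and $\jY=1+|Y|$, and put $\theta=\im(Y\,d\bar Y)$ and $\omega=d\theta=dY\wedge d\bar Y$. For $u=(\xi,q)\in\HH^2$ with $q\ne0$, define
\begin{equation}\label{E:inst}
v=(Y-\xi)^{-1}q,\qquad \mathcal A=\frac{\im(\bar v\,dv)}{1+|v|^2},\qquad \cF=\frac{d\bar v\wedge dv}{(1+|v|^2)^2}.
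\end{equation}
We regard $\mathcal A$ as a connection in all of the variables $(Y,u)$. Its curvature is $\cF$; see \cite{At}. We call \eqref{E:inst} the \emph{singular gauge}. The gauge transformation $\bar v/|v|$ replaces $v$ by $v^{-1}$ and leads to the \emph{regular gauge}, in which $\mathcal A$ is smooth. For fixed $u$ we obtain the instanton $S_u$ with center $\xi$ and size $|q|$. If $\xi=0$ and $r=|Y|$, then
\begin{equation}\label{E:Su}
S_u=\frac{\bar q\,\theta\,q}{r^2(r^2+|q|^2)},\qquad |F_{S_u}|^2=\frac{24|q|^4}{(r^2+|q|^2)^4}.
\end{equation}
We write $J_u$ and $L_u$ for the operators of $S_u$ on $\R^4$.

For $X=(\dot\xi,\dot q)\in\HH^2$, let $Z_X$ be the 1-form $\cF(X,\cdot)$ on $\R^4$, so that $Z_X=\partial_XS_u-d_{S_u}(\mathcal A(X))$. From now on $u$ stays in a compact subset of $\{q\neq0\}$. In the regular gauge,
\[
|\partial_u^i\partial_Y^jZ_X|\le C|X|\jY^{-3-j}.
\]

\begin{lemma}\label{L:Z}
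We have $J_uZ_X=0$, $d_{S_u}^*Z_X=0$ and $\iota_YF_{S_u}=-Z_u$. Moreover,
\begin{equation}\label{E:metric}
\int|Z_X|^2dY=2\pi^2|\dot\xi|^2+4\pi^2|\dot q|^2,\qquad \int\langle\nabla_XZ_{X'},Z_{X''}\rangle\,dY=0,
\end{equation}
where $\nabla_X$ is the covariant derivative of $\mathcal A$ in the direction $X$.
\end{lemma}

\begin{proof}
The first identity holds because every $S_u$ is a solution. The third holds because $v$ is homogeneous of degree zero in $(Y,u)$. Since
\[
dv=(Y-\xi)^{-1}\big(dq-(dY-d\xi)v\big),
\]
the form $\cF$ is invariant when tangent vectors in $\HH^3$ are multiplied on the left by a unit quaternion. Thus $F_{S_u}$ is orthogonal to the K\"ahler form of left multiplication by $i$. Differentiating in $u$, so is $d_{S_u}Z_X$. This says that the 1-form $Z_X(i\,\cdot)=Z_{-iX}$ is coclosed, and $X$ is arbitrary.

For \eqref{E:metric} take $\xi=0$. By parity there is no term mixing $\dot\xi$ and $\dot q$. By the invariance just noted, the integral is a combination of $|\dot\xi|^2$ and $|\dot q|^2$. The first coefficient is $\frac12\int|F_{S_u}|^2=2\pi^2$. For $X=(0,q)$ we have $Z_X=2\bar q\theta q/(r^2+|q|^2)^2$ and $|\theta|^2=3r^2$, which gives $4\pi^2|q|^2$.

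As these coefficients do not depend on $u$, the second integral in \eqref{E:metric} is skew in $(X',X'')$. It is symmetric in $(X,X')$, because by the Bianchi identity $\nabla_XZ_{X'}-\nabla_{X'}Z_X=-d_{S_u}\cF(X,X')$, where $\cF(X,X')=O(\jY^{-2})$, and $Z_{X''}$ is coclosed. A trilinear form with these two symmetries is zero.
\end{proof}

Fix a smooth function $\chi_0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a large number $R$, put
\[
\chi=\chi_0(|v|),\qquad \zeta=\chi_0(|Y-\xi|/R).
\]
Thus $\chi$ vanishes near the center of the instanton, and $\zeta$ vanishes far from it. Let $\cL_u$ be the quadratic form of $L_u$.

\begin{lemma}\label{L:slice}
For every 1-form $\alpha\in W^{1,2}(\R^4)$ of compact support,
\[
\int|\nabla_{S_u}\alpha|^2\le C(\log R)\,\cL_u(\alpha)+C\sup_{|X|=1}\Big|\int\langle\alpha,\zeta Z_X\rangle\Big|^2 .
\]
\end{lemma}

\begin{proof}
Complete the space of such forms in the norm $\|\nabla_{S_u}\alpha\|_{L^2}$, which controls $\|\alpha/\jY\|_{L^2}$ by the Kato and Hardy inequalities. The form $\cL_u$ is non-negative \cite[Lemma 2.3]{Br}, and it is a compact perturbation of the square of the norm. An element of its kernel satisfies $-\Delta|\alpha|\le C\jY^{-4}|\alpha|$, so it decays like $|Y|^{-2}$. The space of such solutions has dimension eight \cite[Proposition 2.7]{Br}, so by Lemma \ref{L:Z} it consists of the $Z_X$.

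Write $\alpha=\alpha^\perp+Z_{X}$, with $\alpha^\perp$ orthogonal to the kernel. Then $\|\nabla\alpha^\perp\|^2\le C\cL_u(\alpha)$. Pair $\alpha$ with $\zeta Z_{X/|X|}$. Since $\|\jY\zeta Z_{X/|X|}\|_{L^2}^2\le C\log R$, we find that $|X|^2$ is also bounded by the right hand side.
\end{proof}

\begin{lemma}\label{L:force}
Let $\varphi=\varphi_0+\varphi_1$ be a 1-form in the singular gauge, with $\varphi_0$ constant and $\varphi_1$ linear in $Y-\xi$. Put $\varpi=\bar{\dot q}\,\omega\,q+\bar q\,\omega\,\dot q$. Then, for $|X|=1$,
\[
\Big|\int\langle J_u(\chi\varphi),\zeta Z_X\rangle\,dY+\pi^2\langle d\varphi,\varpi\rangle\Big|\le C\big(R^{-2}|\varphi_0|+R^{-1}|\nabla\varphi_1|\big).
\]
\end{lemma}

\begin{proof}
Take $\xi=0$. The integral equals $\int\langle\varphi,J_u(\zeta Z_X)\rangle$, and $J_u(\zeta Z_X)$ is supported in $R\le r\le2R$. There $S_u=O(r^{-3})$ and
\[
Z_X=r^{-4}\theta_\varpi-d\big(r^{-2}\im(\bar q\dot q)\big)+O(r^{-4}),\qquad\theta_\varpi=\tfrac12\iota_Y\varpi,
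\]
with the corresponding bounds on derivatives. The second term remains closed after multiplication by $\zeta$. With $g=\zeta r^{-4}$, the form $g\theta_\varpi$ is coclosed, and therefore
\[
J_u(\zeta Z_X)=-r^{-5}(r^5g')'\,\theta_\varpi+O(R^{-6}).
\]
The mean value of $\langle\varphi,\theta_\varpi\rangle$ on the sphere of radius $r$ is $\frac18r^2\langle d\varphi,\varpi\rangle$. So the main term is
\[
-\frac{2\pi^2}{8}\langle d\varphi,\varpi\rangle\,\big[r^5g'\big]_R^{2R}=-\pi^2\langle d\varphi,\varpi\rangle.\qedhere
\]
\end{proof}

\section{A Pair of Strings}\label{S:pair}

Write $x=(z,y)\in\R\times\HH$, with $y=y^0+y^1i+y^2j+y^3k$. We will use the following condition on the components of a curvature in the directions $y^1,y^2,y^3$:
\begin{equation}\label{E:rank}
F_{23},\ F_{31},\ F_{12}\quad\text{span a subspace of dimension at least two.}
\end{equation}

\begin{definition}\label{D:conical}
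A \emph{conical solution} on a ball of $\R^5$ is a smooth $SU(2)$ Yang-Mills connection $B$, on a bundle over the complement of a finite set $\cS$, with two properties. First, \eqref{E:rank} holds at some point. Second, near each $o\in\cS$ there is a gauge in which $|\nabla^i(B-B_o)|=o(|x-o|^{-1-i})$ for all $i$, where $B_o$ is the radial pull-back of an irreducible connection on $S^4$.
\end{definition}

A smooth solution is real analytic in a local Coulomb gauge. So $\sum|[F_{ab},F_{cd}]|^2$, summed over indices from $1$ to $3$, is an analytic function, and \eqref{E:rank} holds on an open dense set.

Let $B$ be a conical solution. Let $\B$ be a ball with compact closure in its domain and with $\partial\B\cap\cS=\emptyset$. Let $x_0\in\B\setminus\cS$ be a point where \eqref{E:rank} holds. We move $x_0$ to the origin and dilate by $1/\ell$, without changing the names of $B$ and $\B$. If $\ell$ is small, then $\B_5(0)\subset\B\setminus\cS$. On $\B_5(0)$ we use the gauge given by parallel transport along the $z$-axis and then radially in $y$. In it, $B=0$ on the axis and $\|B\|_{C^2}=O(\ell^2)$. We put $D=\B_3(0)$.

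\subsection*{The parameters}
Let $\eps$ be small and put
\[
\delta=\eps^{1/2},\qquad R=\eps^{-1/3},\qquad\Lambda=\log(1/\eps),\qquad y_1=y,\qquad y_2=\delta-\bar y .
\]
The strings will lie along the segments $I_j=\{0\le z\le1,\ y_j=0\}$, $j=1,2$. Let $\theta_j=\im(y_jd\bar y_j)$ and $\omega_j=d\theta_j$. With $\mathbf d=\im dy$ we have
\[
\omega_1=-2dy^0\wedge\mathbf d-\mathbf d\wedge\mathbf d,\qquad\omega_2=2dy^0\wedge\mathbf d-\mathbf d\wedge\mathbf d .
\]
On $I_1$ we have $d|y_2|\wedge\theta_2=\delta\,dy^0\wedge\mathbf d$, and hence
\begin{equation}\label{E:far}
\eps^2\,d\big(|y_2|^{-4}\theta_2\big)=\omega_2-4dy^0\wedge\mathbf d=\omega_1\quad\text{on }I_1 .
\end{equation}
The same holds with the indices exchanged.

The parameters of the strings are functions $U_j=(\Xi_j,Q_j)\colon[0,1]\to\HH^2$ of class $W^{2,2}$ which vanish at both ends. For $U=(U_1,U_2)$ we define the balancing operator $\cD$, with values in $L^2$, by
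\begin{align}
\cD(U)_j&=-\pi^2\big(2\Xi_j'',\ 4Q_j''+\nabla_{Q_j}\cU\big),\label{E:D}\\
\cU&=\langle\bar Q_1\omega_1Q_1,\bar Q_2\omega_1Q_2\rangle+\big\langle F_B(t,0),\,\bar Q_1\omega_1Q_1+\bar Q_2\omega_2Q_2\big\rangle .\label{E:U}
\end{align}
The first term of $\cU$ is unchanged if $\omega_1$ is replaced by $\omega_2$. By Proposition \ref{P:ode} of Appendix \ref{A:ode}, for small $\ell$ there is a zero $U_*$ of $\cD$ at which $\cD'(U_*)$ is invertible. Both of its components are close to $(0,f_0e)$, where $f_0$ is the positive solution of \eqref{E:profile} and $e$ is a unit quaternion. We fix such an $\ell$, and we consider only $U$ with $\|U-U_*\|_{W^{2,2}}\le r_0$, where $r_0$ is small.

The letter $C$ denotes absolute constants, and $\approx$ means comparable up to such constants. The symbols $\lesssim$ and $O(\cdot)$ allow a power of $\Lambda$, and a constant depending on $B$, $\B$ and $\ell$, but not on $\eps$ or $U$.

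\subsection*{Coordinates and weights}
For each $j$ we use bispherical coordinates $(s,w)\in\R\times(\HH\cup\infty)$ with poles at the ends $o_j,o_j'$ of $I_j$. We omit the index $j$ when we can. Put $t=(1+e^{-s})^{-1}$ and $\tau=t(1-t)=dt/ds$. The coordinates are defined by
\begin{equation}\label{E:coord}
z=\tfrac12+\Omega\sinh s,\qquad y_j=\frac{2\Omega\,w}{1+|w|^2},\qquad \frac1\Omega=\frac1\tau-\frac{4|w|^2}{1+|w|^2}.
\end{equation}
Then $e^s=|x-o_j|/|x-o_j'|$ and $\Omega=|x-o_j||x-o_j'|$. The \emph{slices} $\{s=\text{const}\}$ are spheres, except for one hyperplane. On $I_j$ we have $w=0$ and $t=z$. We set $Y=w/\eps$. The Euclidean metric is
\begin{equation}\label{E:g}
\Omega^2ds^2+\lambda^2|dY|^2,\qquad\lambda=\frac{2\eps\Omega}{1+|w|^2},
\end{equation}
and we have $y_j=\lambda Y$ and $\nabla_Y\Omega=2\lambda^2Y$.

Let $\sigma_j$ be the distance to $\{o_j,o_j'\}$, and put
\[
\rho_j=\dist(x,I_j)+\eps\sigma_j,\qquad k_j=\rho_j/\sigma_j,\qquad m_j=\eps^2k_j^{-2}.
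\]
On $\B_4(0)$ we have $\Omega\approx\tau\approx\sigma_j$, $|\nabla t|\approx1$ and $k_j\approx\min(1,\eps\jY)$. By \eqref{E:g}, for any function $\phi\geq0$,
\begin{equation}\label{E:vol}
\int_D\phi(t_j)\,k_j^{-\nu}\sigma_j^{-4}\,dx\le C_\nu\int_0^1\phi\,dt\cdot
\begin{cases}\Lambda,&\nu=4,\\ \eps^{4-\nu},&\nu>4.\end{cases}
\end{equation}
On $D$ we define
\[
\rho=\min(\rho_1,\rho_2),\qquad\sigma=\Big(\sum|x-o|^{-3}\Big)^{-1/3},\qquad k=\rho/\sigma,\qquad m=\eps^2k^{-2},
\]
where the sum is over the four ends. On the half-space $P_1=\{|y_1|\le|y_2|\}$ these four functions are comparable to those with index $1$, and similarly on the other half-space.

Let $r=\min(1,\dist(x,\cS))$. On $\B\setminus D$ we put $\rho=r$, $\sigma=r^\gamma$ and $k=\rho/\sigma$, where $\gamma\in(\frac12,1)$ will be fixed in Theorem \ref{T:outer}. Note that
\begin{equation}\label{E:sigmarho}
\sigma^2\le C\rho/\eps\quad\text{on }\B .
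\end{equation}

\subsection*{The approximate solution}
Put $u_j=(\xi_j,q_j)=U_j/2\tau$, regarded as a function of $s_j$. It is uniformly close to $(0,f_0e/2\tau)$, so it stays in a fixed compact subset of $\{q\ne0\}$. By Hardy's inequality, $\partial_tu_j$ and $\tau\partial_t^2u_j$ are bounded in $L^2(0,1)$. Hence
\begin{equation}\label{E:h}
h_j:=1+\tau^{-1}\big(|\partial_su_j|+|\partial_s^2u_j|\big)\quad\text{satisfies}\quad\int_0^1h_j^2\,dt\le C,
\end{equation}
and $|\partial_su_j|\le C\tau^{1/2}$. We write $h=h_1+h_2$.

Let $S_j$, $v_j$ and $\chi_j$ be the pull-backs of $\mathcal A$, $v$ and $\chi$ by the map $x\mapsto(Y_j,u_j(s_j))$. There is no singularity at $w=\infty$, where $v_j$ is a smooth function of $w^{-1}$. Fix $\eta\in C_0^\infty(D)$ with $\eta=1$ on $\B_2(0)$, and define
\begin{equation}
A^0=\chi_1\chi_2B+\eta(\chi_2S_1+\chi_1S_2)\ \text{ on }D,\qquad A^0=B\ \text{ on }\B\setminus D .
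\end{equation}
The \emph{center curves} are the closures of the arcs $Y_j=\xi_j(s_j)$. Near them $A^0=S_j$. So the regular gauge extends $A^0$ across these curves, except for their ends.

In the Euclidean metric, a derivative in $Y$ costs a factor $\rho_j^{-1}$ and a derivative in $s$ costs $\sigma_j^{-1}$. The function $\partial_s^2u_j$ enters $\nabla S_j$ only through the $ds$ component of $S_j$. So \eqref{E:inst} gives
\begin{equation}\label{E:S}
|S_j|\le Cm_j\rho_j^{-1},\qquad|\nabla S_j|\le Cm_j\big(\rho_j^{-2}+h_j\sigma_j^{-1}\big)\qquad\text{where }|v_j|\le2 .
\end{equation}
The form $d\chi_j$ obeys the same bounds. In the regular gauge they hold on $\{|w|\le1\}$, with $m_j$ replaced by $1$. Also $|F_{S_j}|\le Cm_j\rho_j^{-2}$ on all of $D$, and therefore
\begin{equation}\label{E:F0}
|F_{A^0}-F_B|\le Cm\rho^{-2}\quad\text{on }D .
\end{equation}

We write $L=L_{A^0}$. In the following norms, and whenever it is applied to a perturbation of $A^0$, $\nabla$ is the covariant derivative of $A^0$:
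\begin{gather*}
\|f\|_0=\|kf\|_{L^2(\B)},\qquad\|a\|_1=\big\|\sigma^{-1}(\rho^{-1}|a|+|\nabla a|)\big\|_{L^2(\B)},\\
\|a\|_2=\|a\|_1+\|\nabla^2a\|_0 .
\end{gather*}
The corresponding spaces are $\cW_0$, $\cW_1$, $\cW_2$. Through the singular gauge we regard elements of $\cW_0$ as forms with values in the bundle of $B$. Then $\cW_0$ does not depend on $U$.

\begin{lemma}\label{L:local}
We have $\|\sigma^{-1}ha\|_{L^2(D)}\lesssim\|a\|_1$. If $a$ vanishes outside a fixed compact subset of $D$, then $\|a\|_2\lesssim\|La\|_0+\|a\|_1$. On each set $V=\B_{\rho(x)/10}(x)\cap\B$,
\begin{equation}\label{E:sob}
\rho^{1/2}\big(\|a\|_{L^{10}(V)}+\|\nabla a\|_{L^{10/3}(V)}\big)\lesssim\sigma\rho^{-1/2}\|a\|_{2,V}\lesssim\eps^{-1/2}\|a\|_{2,V},
\end{equation}
where $\|a\|_{2,V}$ is the norm computed on $V$.
\end{lemma}

\begin{proof}
The weights are constant on $V$ up to bounded factors, and $\B$ minus the singular points is covered by such sets with bounded overlap. By the trace inequality, the integral of $|a|^2$ over the part of a slice in $V$ is at most $C\rho\int_V(\rho^{-2}|a|^2+|\nabla a|^2)$. With \eqref{E:h} and the coarea formula, this gives the first claim.

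If $V$ meets $D$, then by \eqref{E:S} one of our gauges has $|A^0|\le C\rho^{-1}$ and $|\nabla A^0|\le C(\rho^{-2}+h\sigma^{-1})$ on $V$. The second claim now follows from the first and the interior estimate for the flat Laplacian. The last claim is the Sobolev inequality, together with \eqref{E:sigmarho}.
\end{proof}

\subsection*{The error}
On the tube $T_j=\{|Y_j|\le3R\}$ we have $k\le C\eps^{2/3}$. For a 1-form $f$, let $f_Y$ be its restriction to the slices, measured in the flat metric $|dY|^2$. Define $\Pi_jf\colon(0,1)\to\HH^2$ by
\begin{equation}
\langle\Pi_jf(t),X\rangle=\frac2\tau\int\Omega^2\langle f_Y,\zeta Z_X\rangle\,dY ,
\end{equation}
where $\zeta$ and $Z_X$ are formed with $u=u_j(s)$. Put $\Pi=(\Pi_1,\Pi_2)$. Since
\[
\|kf\|_{L^2(T_j)}^2\geq C^{-1}\eps^4\int_0^1\tau^2\,\|\jY f_Y\|^2_{L^2(|Y|\le3R)}\,dt,
\]
the Cauchy-Schwarz inequality gives
\begin{equation}\label{E:Pi}
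\|\Pi_jf\|_{L^2(0,1)}\le C\eps^{-2}\|kf\|_{L^2(T_j)} .
\end{equation}

\begin{theorem}\label{T:error}
We have $\|\cR(A^0)\|_0\lesssim\eps^{3/2}$ and $\|\Pi\cR(A^0)-\cD(U)\|_{L^2}\lesssim\eps^{1/6}$.
\end{theorem}

\begin{proof}
Outside $D$ we have $\cR(A^0)=0$, and on $D\setminus\B_2(0)$ we have $|\cR(A^0)|\lesssim\eps^2h$. We treat $P_1\cap\B_2(0)$; the other half is the same, up to terms of order $\delta$ in $\nabla B$. Here
\[
A^0=S+\chi b,\qquad S=S_1,\quad\chi=\chi_1,\quad b=B+S_2 .
\]
Since $\rho_2\geq\delta/2$ on $P_1$, \eqref{E:S} gives
\begin{equation}\label{E:b}
|b|\lesssim\delta+\rho,\qquad|\nabla b|\lesssim1+\eps h_2 .
\end{equation}

\emph{Step 1: three majorants.} Put
\[
W_1=\delta m\rho^{-2},\qquad W_2=m\rho^{-1}\sigma^{-1}h_1,\qquad W_3=\eps m\rho^{-1}h_2 .
\]
We claim that, on $P_1\cap D$,
\begin{equation}\label{E:W}
\|W_1\|_0\lesssim\eps^{3/2},\qquad\|W_2\|_0\lesssim\eps^2,\qquad\|W_3\|_0\lesssim\eps^{9/4}.
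\end{equation}
The first two follow from \eqref{E:vol} with $\nu=6$ and $\nu=4$. For the third, $\rho\geq C^{-1}\eps\sigma$ gives $kW_3\le C\eps^{9/4}|y|^{-5/4}h_2$. The set $D\cap\{|y|\le\varrho\}$ is covered by $C/\varrho$ balls of radius $\varrho$, so it meets any sphere or hyperplane in area at most $C\varrho^3$. Hence the integrals of $|y|^{-5/2}$ over the slices of the second string in $D$ are bounded. Now use \eqref{E:h} and the coarea formula.

\emph{Step 2: one string.} By \eqref{E:g}, the energy of any connection is the integral of $\Omega|F_{YY}|^2+\lambda^2\Omega^{-1}|F_s|^2$ with respect to $ds\,dY$. Here $F_{YY}$ is the restriction of $F$ to the slices, and $F_s=\iota_{\partial_s}F$. Therefore
\begin{equation}\label{E:RY}
\cR(A)_Y=\lambda^{-2}\Big(d_{A_Y}^*F_{YY}-\iota_{\nabla_Y\log\Omega}F_{YY}-\Omega^{-1}\nabla_s(\lambda^2\Omega^{-1}F_s)\Big).
\end{equation}
The component of $\cR(A)$ normal to the slices has length $\lambda^{-4}|d^*_{A_Y}(\lambda^2\Omega^{-1}F_s)|$. For $A=S$ we have $F_s=Z_{u_s}$, so Lemma \ref{L:Z} gives
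\begin{equation}\label{E:RS}
\Omega^2\cR(S)_Y=2\Omega Z_u-Z_{u_{ss}}-\Omega^{-1}\Omega_sZ_{u_s}-(\nabla_{u_s}Z)_{u_s}.
\end{equation}
The normal component has length at most $\lambda^{-4}|\nabla_Y(\lambda^2\Omega^{-1})|\,|Z_{u_s}|$. These formulae show that $|\cR(S)|\lesssim W_2$ where $|w|\le1$. Where $|w|\geq1$ the same bound follows from \eqref{E:RY}, written in the conformal coordinate $w^{-1}$. Indeed, the first term again vanishes, the gradient of $\log\Omega$ along the slice is $O(\tau)$, $F_{YY}$ is $O(\eps^2)$, and $F_s$ and its first derivatives are $O(\eps^2\tau h_1)$.

On $T_1$ we have $\Omega=\tau(1+O(k^2))$ and $\Omega^{-1}\Omega_s=\tau_t+O(k^2)$. Since $\partial_s=\tau\partial_t$ and $\tau_{tt}=-2$,
\[
u_{ss}+\tau_tu_s-2\tau u=\tau(\tau u)_{tt}=\tfrac12\tau U_1'' .
\]
Pair \eqref{E:RS} with $\zeta Z_X$ and use \eqref{E:metric}. The cutoff causes a relative error $O(R^{-2})$, so
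\begin{equation}\label{E:PiS}
\Pi_1\cR(S)=-\pi^2(2\Xi_1'',4Q_1'')+O(\eps^{2/3}h_1).
\end{equation}

\emph{Step 3: the size of the interaction.} Write
\[
\cR(A^0)=\cR(S)+\chi\cR(b)+\cJ b+\mathcal Q,\qquad\cJ b=J_S(\chi b)-\chi\,d^*db ,
\]
where $\mathcal Q$ is at least quadratic in $b$. The operator $\cJ$ has order one. Each term of $\cJ b$ and $\mathcal Q$ contains $S$ or is supported where $1\le|v|\le2$. So \eqref{E:S} and \eqref{E:b} give
\begin{align*}
|\cJ b|&\lesssim m\big(\rho^{-1}|\nabla b|+(\rho^{-2}+h_1\sigma^{-1})|b|\big)\lesssim W_1+W_2+W_3,\\
|\mathcal Q|&\lesssim m\big(|b||\nabla b|+\rho^{-1}|b|^2\big)\lesssim(\delta+\rho)(W_2+W_3).
\end{align*}
Next, $\cR(B)=0$ and $|B|\lesssim\rho_2$. By Step 2 for the second string and \eqref{E:S}, we get $|\cR(b)|\lesssim m_2\rho_2^{-1}\sigma_2^{-1}h_2$. Thus $\|k_2\cR(b)\|_{L^2(P_1\cap D)}\lesssim\eps^2$. As $k\le Ck_2$, the first assertion of the theorem follows.

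On $T_1$ we have $k\lesssim\eps^{1/6}k_2$ and $\delta+\rho\lesssim\delta$. By \eqref{E:Pi}, the terms $\chi\cR(b)$ and $\mathcal Q$ contribute $O(\eps^{1/6})$ to $\Pi_1\cR(A^0)$ in $L^2$.

\emph{Step 4: the projection of $\cJ b$.} For fixed $t$, let $\Gamma(t)$ be the matrix of Cartesian derivatives, at the point $(t,0)$, of the form
\[
B+\eps^2|y_2|^{-4}\,\bar Q_2(t)\,\theta_2\,Q_2(t).
\]
The derivatives in the direction $z$ vanish. We claim that on $T_1$
\begin{equation}\label{E:Gamma}
\nabla b=\Gamma(t_1)+O(\eps^{1/6}+\eps h_2).
\end{equation}
For $B$ this is clear, because $|x-(t_1,0)|\lesssim\eps^{2/3}$. If $\sigma_2\le\eps^{1/4}$, then $\nabla S_2$ and the second part of $\Gamma$ are both $O(\delta+\eps h_2)$, by \eqref{E:S}. If $\sigma_2\geq\eps^{1/4}$, then $|w_2|\lesssim\eps^{1/4}$ and $|Y_2|^{-1}\lesssim\delta$. By \eqref{E:Su}, $S_2$ then differs from $\lambda_2^2|y_2|^{-4}\bar q_2\theta_2q_2$ by a form whose derivative is $O(\delta+\eps h_2)$. Moreover
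\[
\lambda_2q_2=\eps\big(Q_2(t_1)+O(\delta)\big),\qquad|\nabla(\lambda_2q_2)|\lesssim\eps,\qquad y_2=\delta\big(1+O(\eps^{1/6})\big).
\]
This proves \eqref{E:Gamma}.

Now linearize \eqref{E:RY}. The first term contributes $\lambda^{-2}\cJ_ub_Y$ to $(\cJ b)_Y$, where
\[
\cJ_u\varphi=J_u(\chi\varphi)-\chi\,d^*d\varphi,\qquad|\cJ_u\varphi|\le C\big(\jY^{-3}|\nabla\varphi|+\jY^{-4}|\varphi|\big).
\]
The other two terms contribute expressions of two kinds. In the first kind, a factor $\rho^{-1}$ in the bound for $\cJ b$ is replaced by $\sigma^{-1}$, or $u_{ss}$ occurs. In the second kind, $b$ is differentiated normally to the slice, in a direction which differs from $\partial_z$ by $O(k)$. Their total length is
\[
O\big(k(W_1+W_2+W_3)+m\rho^{-1}|\partial_zb|\big).
\]
By \eqref{E:Gamma}, $m\rho^{-1}|\partial_zb|\lesssim\eps^{1/6}W_2+W_3$. So \eqref{E:W} and \eqref{E:Pi} show that these terms contribute $O(\eps^{1/6})$ to the projection.

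The parametrization $Y\mapsto x$ of a slice has differential $2\eps\tau(\mathrm{id}+O(k))$ and second derivatives $O(\eps^2\tau)$. Hence
\[
\nabla_Yb_Y=(2\eps\tau)^2\big(\Gamma_{yy}(t)+O(\eps^{1/6}+\eps h_2+\delta/\tau)\big),
\]
where $\Gamma_{yy}$ is the block of $\Gamma$ in the $y$ directions. Let $\varphi=\varphi_0+\varphi_1$ be the affine form with gradient $(2\eps\tau)^2\Gamma_{yy}$ and with the same mean as $b_Y$ on $\{|Y|\le1\}$. Then $|\varphi_0|\lesssim\eps\tau\delta$. The Poincar\'e inequality on the unit ball and Hardy's inequality along rays give, on $\{|Y|\le3R\}$,
\[
\|\jY\cJ_u(b_Y-\varphi)\|_{L^2}\le C\|\jY^{-2}\nabla_Y(b_Y-\varphi)\|_{L^2}.
\]
So $b_Y-\varphi$ contributes $O(\eps^{1/6}+\eps^{-2}\|W_3\|_0+\delta)=O(\eps^{1/6})$ to the projection in $L^2$.

Finally, $\cJ_u\varphi=J_u(\chi\varphi)$ and $\Omega^2\lambda^{-2}=(1+O(\eps^{4/3}))/4\eps^2$. By \eqref{E:far}, $d\varphi$ is $(2\eps\tau)^2$ times the restriction of $F_B(t,0)+\bar Q_2\omega_1Q_2$ to the $y$ directions. Lemma \ref{L:force} shows that $\varphi$ contributes
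\[
-\pi^2\big\langle F_B(t,0)+\bar Q_2\omega_1Q_2,\ \bar{\dot q}\,\omega_1Q_1+\bar Q_1\omega_1\dot q\big\rangle+O(\eps^{-1}\delta R^{-2}+R^{-1})
\]
to $\langle\Pi_1\cJ b,X\rangle$. This is $-\pi^2\langle\nabla_{Q_1}\cU,\dot q\rangle+O(\eps^{1/6})$. Together with \eqref{E:PiS} it proves the theorem.
\end{proof}

\section{Bounds for the Linearized Equation: Near the Strings}\label{S:inner}

We call a 1-form $a$ \emph{orthogonal} if $\int\langle a_Y,\zeta Z_X\rangle\,dY=0$ for all $X$, on almost every slice of each string. A \emph{multiplier} is a form supported in $T_1\cup T_2$ which on $T_j$ is given by
\begin{equation}\label{E:mult}
M=\sigma^2\Omega^{-1}\lambda^{-2}\zeta Z_{X_j(s)}
\end{equation}
for some $\HH^2$-valued $X_j$. By \eqref{E:metric}, $\Pi_jM$ is obtained from $X_j$ by a positive definite matrix which is $C^1$ in $s$. Computing both sides in terms of $X_j$ gives
\begin{equation}\label{E:M}
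\|M\|_0\lesssim\eps^2\|\Pi M\|_{L^2}.
\end{equation}

\begin{theorem}\label{T:inner}
For each $f\in\cW_0$ there is a unique orthogonal $a$ with $a/\sigma\in W^{1,2}_0(D)$ such that
\[
La=f+M\quad\text{on }D
\]
for some multiplier $M$. It satisfies $\|a\|_1+\|\eta a\|_2+\|M\|_0\lesssim\|f\|_0$.
\end{theorem}

We first compare $L$ with $L_u$ on the larger tubes $T_j'=\{|Y_j|\le\eps^{-2/5}\}$. On them $k\le C\eps^{3/5}$, so they are disjoint. We use the regular gauge and the orthonormal frame $\Omega^{-1}\partial_s$, $\lambda^{-1}\partial_Y$. Consider the Levi-Civita connection form, the differentials of $\log\Omega$ and $\log\lambda$, and the difference between $A^0$ and the form $S_{u(s)}$, taken with no $ds$ component. By \eqref{E:S} and \eqref{E:b}, all of these are $O(\sigma^{-1})$, and their derivatives are $O(\sigma^{-1}(\rho^{-1}+h))$. Also $F_{A^0}=F_{S_u}+O(\sigma^{-1}\rho^{-1})$. Hence
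\begin{equation}\label{E:model}
(La)_Y=-\Omega^{-2}\partial_s^2a_Y+\lambda^{-2}L_ua_Y+O\big(\sigma^{-1}(|\nabla a|+\rho^{-1}|a|+h|a|)\big),
\end{equation}
where the error is measured in the Euclidean metric. For $a\in\cW_1$ this holds in the sense of distributions.

\begin{lemma}\label{L:feedback}
If $a\in\cW_1$ is orthogonal, then the distribution $\Pi La$ lies in $L^2$, and $\|\Pi La\|_{L^2}\lesssim\eps^{-4/3}\|a\|_1$.
\end{lemma}

\begin{proof}
By \eqref{E:Pi} and Lemma \ref{L:local}, the error term in \eqref{E:model} contributes $O(\eps^{-2}\eps^{2/3}\|a\|_1)$. Differentiating the orthogonality condition twice gives
\[
-\int\langle\partial_s^2a_Y,\zeta Z_X\rangle=2\int\langle\partial_sa_Y,\partial_s(\zeta Z_X)\rangle+\int\langle a_Y,\partial_s^2(\zeta Z_X)\rangle .
\]
For $|X|=1$ we have $|\partial_s(\zeta Z_X)|\le C\jY^{-3}$ and $|\partial_s^2(\zeta Z_X)|\le C\tau h\jY^{-3}$. So the first term of \eqref{E:model} contributes no more than the error term.

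For the second term, note that $\Omega^2\lambda^{-2}=(1+\eps^2|Y|^2)^2/4\eps^2$, and integrate by parts in $Y$. Since $L_uZ_X=0$,
\[
\big|L_u\big((1+\eps^2|Y|^2)^2\zeta Z_X\big)\big|\le CR^{-2}\jY^{-3}.
\]
The contribution is therefore $O(\eps^{-2}R^{-2}\tau^{-1}\|a_Y/\jY\|_{L^2(|Y|\le3R)})$. The norm of this in $L^2(dt)$ is $O(\eps^{-4/3}\|a\|_1)$.
\end{proof}

We use two Hardy inequalities for $\alpha\in W_0^{1,2}(D)$:
\begin{equation}\label{E:hardy}
\int\rho^{-2}|\alpha|^2\le2\int|\nabla\alpha|^2,\qquad\int|d\log\sigma|^2|\alpha|^2\le\frac49\int|\nabla\alpha|^2 .
\end{equation}
By Kato's inequality it suffices to prove them for functions. The first holds because $\rho_j\geq|y_j|$. The second is the inequality $\int|d\log g|^2\alpha^2\le4\int|d\alpha|^2$ for the positive superharmonic function $g=\sigma^{-3}$. Let $\cL$ be the symmetric bilinear form of $L$.

\begin{lemma}\label{L:coercive}
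If $\alpha\in W_0^{1,2}(D)$ and $\sigma\alpha$ is orthogonal, then
\[
\cL(\sigma\alpha,\sigma^{-1}\alpha)=\cL(\alpha,\alpha)-\int|d\log\sigma|^2|\alpha|^2\geq\frac1{C\Lambda}\int|\nabla\alpha|^2 .
\]
\end{lemma}

\begin{proof}
The equality is a direct computation. Choose $\beta_0,\beta_1,\beta_2$ with $\sum\beta_i^2=1$, such that for $j=1,2$ the function $\beta_j$ equals $1$ on $T_j$ and is supported in $T_j'$. Taking them to be functions of $\log|Y_j|$, we can arrange that $|d\beta_i|\le C/\Lambda\rho$. Put $\alpha_i=\beta_i\alpha$. By \eqref{E:hardy},
\[
\cL(\alpha,\alpha)\geq\sum\cL(\alpha_i,\alpha_i)-C\Lambda^{-2}\|\nabla\alpha\|^2,\qquad\sum\|\nabla\alpha_i\|^2\geq\|\nabla\alpha\|^2 .
\]
So it is enough to prove the inequality for each $\alpha_i$, up to an error $O(\eps^{3/5})\|\nabla\alpha\|^2$.

On the support of $\alpha_0$, \eqref{E:F0} gives $|F_{A^0}|\le|F_B|+C\eps^{2/3}\rho^{-2}$. Since $\ell$ is small, so is $F_B$ on $D$. Hence $\cL(\alpha_0,\alpha_0)\geq\frac79\|\nabla\alpha_0\|^2$, and we apply the second inequality of \eqref{E:hardy}.

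On $T_j'$ we have $|d\log\sigma|\le\sigma^{-1}\le C\eps^{3/5}\rho^{-1}$. So the term containing $d\log\sigma$ is an allowed error, as are the differences listed before \eqref{E:model}. Up to such errors, $\|\nabla\alpha_j\|^2$ is the sum of $\int\|\nabla_{S_u}(\alpha_j)_Y\|^2_{L^2(dY)}\,dt$ and a non-negative term, and $\cL(\alpha_j,\alpha_j)$ is the sum of $\int\cL_u((\alpha_j)_Y)\,dt$ and the same term. On the part of a slice inside $T_j$, $\sigma$ is constant up to a factor $1+O(\eps^{2/3})$. As $\sigma\alpha$ is orthogonal,
\[
\Big|\int\langle(\alpha_j)_Y,\zeta Z_X\rangle\Big|\lesssim\eps^{2/3}|X|\,\|(\alpha_j)_Y/\jY\|_{L^2(dY)} .
\]
Now apply Lemma \ref{L:slice} on each slice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:inner}]
The forms $\alpha\in W_0^{1,2}(D)$ for which $\sigma\alpha$ is orthogonal make up a closed subspace. On it the bilinear form $\cL(\sigma\alpha,\sigma^{-1}\alpha')$ is bounded, by \eqref{E:F0} and \eqref{E:hardy}, and it is coercive by Lemma \ref{L:coercive}. Also $|\int\langle f,\sigma^{-1}\alpha'\rangle|\le C\|f\|_0\|\nabla\alpha'\|$. The Lax-Milgram theorem gives a unique orthogonal $a=\sigma\alpha$ such that $La-f$ annihilates $\sigma^{-2}a'$ for every orthogonal $a'$ in the same space. Moreover $\|a\|_1\lesssim\|f\|_0$.

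Every test form is the sum of an orthogonal form and of forms $\zeta Z_{X(s)}$, where $X\in W^{1,2}$ is determined by its slice integrals. The pairing of $Y$ components has density $\Omega\lambda^2\,ds\,dY$. So the condition on $La-f$ says exactly that it has the form \eqref{E:mult}, with $X_j\in W^{-1,2}_{loc}$. By Lemma \ref{L:feedback} and \eqref{E:Pi}, $\Pi M=\Pi La-\Pi f$ lies in $L^2$, with norm $O(\eps^{-2}\|f\|_0)$. Thus the $X_j$ are functions, and \eqref{E:M} bounds $M$. Lemma \ref{L:local} then bounds $\|\eta a\|_2$.
\end{proof}

\section{Bounds for the Linearized Equation: The Whole Ball}\label{S:outer}

We use the following maximum principle several times. Suppose a non-negative subharmonic function on the complement of a finite set in $\B$ vanishes on $\partial\B$ and is $o(|x-o|^{-3})$ at each point $o$ of the set. Then it is zero, by comparison with small multiples of $\sum|x-o|^{-3}$.

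Let $\cW_i(B)$ be the spaces defined like $\cW_i$, but with the connection $B$ and with the weights $\rho=r$, $\sigma=r^\gamma$ on all of $\B$.

\begin{theorem}\label{T:outer}
There is a $\gamma\in(\frac12,1)$ for which
\[
L_B\colon\{a\in\cW_2(B):d_B^*a=0\text{ on }\partial\B\}\to\cW_0(B)
\]
is surjective. Hence it has a bounded right inverse $\mathcal G$.
\end{theorem}

\begin{proof}
The limits in Definition \ref{D:conical} are irreducible. So there is a $\kappa>0$ such that, on all small spheres of radius $r$ about points of $\cS$, the covariant Laplacian of $B$ on the adjoint bundle is at least $\kappa(\kappa+3)r^{-2}$.

If we add the condition that the tangential part of $a$ vanishes on $\partial\B$, we get an elliptic, formally self-adjoint boundary value problem. By the theory of Lockhart and McOwen \cite{LM}, such a problem, on a manifold with asymptotically conical or cylindrical ends, is Fredholm in the weighted spaces for all weights outside a discrete set. We fix such a $\gamma$ with $\frac12<\gamma<\min(1,\frac12+\kappa)$. The range in the theorem is then closed.

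Let $b$ annihilate the range, so that $r^{\gamma-1}b\in L^2$. Then $L_Bb=0$, and $b$ is smooth on $\bar\B\setminus\cS$. On $\partial\B$, both $d_B^*b$ and the tangential part of $b$ vanish. Since the tangential part of $a$ is free, Green's formula also gives $\iota_{\mathbf n}d_Bb=0$ there, where $\mathbf n$ is the normal. Interior estimates give $|b|+r|\nabla_Bb|=O(r^{-3/2-\gamma})$. We must show that $b=0$.

As $B$ is a solution, $J_Bd_B=0$ and $d_B^*J_B=0$. So $\psi=d_B^*b$ satisfies $d_B^*d_B\psi=0$. Near a point of $\cS$, let $g(r)$ be the root mean square of $|\psi|$ on the sphere of radius $r$. Where $g>0$,
\[
g''+4r^{-1}g'\geq\kappa(\kappa+3)r^{-2}g .
\]
Equality holds for $r^{-3-\kappa}$, and $g=O(r^{-5/2-\gamma})=o(r^{-3-\kappa})$. By comparison $g$ is bounded, and hence so is the subharmonic function $|\psi|$. The maximum principle gives $\psi=0$, and therefore $J_Bb=0$.

Choose a smooth section $\upsilon_0$, supported near $\partial\B$, with $\upsilon_0=0$ and $\nabla_{\mathbf n}\upsilon_0=b(\mathbf n)$ on $\partial\B$. Then $\tilde b=b-d_B\upsilon_0$ and $\iota_{\mathbf n}d_B\tilde b$ vanish on $\partial\B$. Extend $\tilde b$ by zero to a slightly larger ball. It solves $J_B\tilde b=0$ weakly off $\cS$.

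We claim that $\tilde b$ is locally of the form $d_B\upsilon$. Let $V$ be a small ball on which $B$ is analytic, and solve $d_B^*d_B\upsilon_1=d_B^*\tilde b$ on $V$. Then $b_1=\tilde b-d_B\upsilon_1$ satisfies $L_Bb_1=0$, so it is analytic. Suppose that $b_1=d_B\upsilon_2$ near one point of $V$. Along the rays from that point this is a linear ordinary differential equation for $\upsilon_2$ with analytic coefficients. It extends $\upsilon_2$ analytically to $V$, and the identity $b_1=d_B\upsilon_2$ persists. So the set of points where the claim holds is open and closed. It contains the exterior of $\B$, which proves the claim.

A parallel section commutes with the curvature, so it vanishes by \eqref{E:rank}. Thus the local primitives are unique, and they define a global $\upsilon$ which is zero outside $\B$. We now have $b=d_B(\upsilon+\upsilon_0)$ and $d_B^*b=0$. So $|\upsilon+\upsilon_0|$ is subharmonic. It vanishes on $\partial\B$, and it is $O(r^{-1/2-\gamma})$ by integration of the bound on $b$. Hence it is zero, and $b=0$.
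\end{proof}

\begin{theorem}\label{T:param}
There are linear maps $f\mapsto a$, $f\mapsto M$ and $\cK$ on $\cW_0$ such that $a$ is orthogonal, $d_B^*a=0$ on $\partial\B$, $M$ is a multiplier, and
\[
La=f+\cK f+M,\qquad\|a\|_2+\|M\|_0\lesssim\|f\|_0,\qquad\|\cK f\|_0\lesssim\eps^{1/8}\|f\|_0 .
\]
\end{theorem}

\begin{proof}
Let $a_{in}$ and $M$ be given by Theorem \ref{T:inner}. Then $L(\eta a_{in})=f+M-f'$, where
\[
f'=(1-\eta)f-[L,\eta]a_{in}
\]
vanishes on $\B_2(0)$ and has $\|f'\|_0\lesssim\|f\|_0$. Put $a_{out}=\mathcal Gf'$. It solves the homogeneous equation on $\B_2(0)$, so its $C^2$ norm on $\B_{3/2}(0)$ is $O(\|f\|_0)$.

Let $\varrho=\eps^{1/4}$. Let $\beta$ be a cutoff function which is $0$ within distance $\varrho$ of $I_1$ and $1$ beyond distance $2\varrho$, with $|\nabla^i\beta|\le C\varrho^{-i}$. We set
\[
a=\eta a_{in}+\beta a_{out},\qquad\cK f=[L_B,\beta]a_{out}+(L-L_B)(\beta a_{out}).
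\]
Since $\beta$ vanishes on the tubes, $a$ is orthogonal. Since $\sigma^{-1}\rho^{-1}$ is bounded in $L^2(D)$, we have $\|\beta a_{out}\|_2\lesssim\|f\|_0$. On the support of $\beta$ in $D$ we have $m\le C\eps^{3/2}$, so \eqref{E:S} and Lemma \ref{L:local} bound the second term of $\cK f$ by $O(\eps^{3/2}\|f\|_0)$. For the first term,
\[
\|[L_B,\beta]a_{out}\|_0^2\lesssim\|f\|_0^2\,\varrho^{-2}\int_{\dist(x,I_1)\le2\varrho}\sigma^{-2}\,dx\lesssim\varrho\,\|f\|_0^2 .\qedhere
\]
\end{proof}

\section{Inserting Four Singular Points}\label{S:glue}

We state the gluing theorem in the original scale.

\begin{theorem}\label{T:glue}
Let $B$, $\B$ and $x_0$ be as in Section \ref{S:pair}. Let $\ell$ be sufficiently small, and put $D=\B_{3\ell}(x_0)$. For all sufficiently small $\eps$ there is a conical solution $A=B+\alpha$ on $\B$, whose singular points are those of $B$ and the four points $x_0+\ell(z,y)$ with $z\in\{0,1\}$, $y\in\{0,\sqrt\eps\}$. The form $\alpha$ is locally in $L^{10}$ away from $\cS$ and two arcs in $D$ of total length at most $3\ell$. As $\eps\to0$:
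\begin{itemize}
\item[(i)] $\alpha\to0$ in $L^{2p}(\B)$ and $\nabla_B\alpha\to0$ in $L^p(\B)$, for $1\le p<2$;
\item[(ii)] $\alpha\to0$ in $L^{10}$ and $F_A\to F_B$ in $L^{10/3}$, on compact subsets of $\B\setminus(\bar D\cup\cS)$;
\item[(iii)] $F_A-F_B=F'+F''$, where $\|F''\|_{X^2}\to0$, $F'$ is supported in $D$, and
\[
\int_{\B_\varrho(x)}|F'|^2\le C_1\min(\varrho,\ell)\quad\text{for all }x,\varrho,
\]
with an absolute constant $C_1$;
\item[(iv)] $\int_D|F_A|^p\to\infty$ for every $p>2$.
\end{itemize}
\end{theorem}

\begin{proof}
We return to the dilated picture.

\emph{Step 1: a fixed point.} Consider
\[
\mathcal E(a)=\cR(A^0+a)+d_{A^0+a}d_{A^0}^*a=\cR(A^0)+La+N(a).
\]
Here $|N(a)|\le C(|a||\nabla a|+|a|^3)$. By \eqref{E:sob} and H\"older's inequality on each set $V$,
\begin{equation}\label{E:N}
\|N(a)\|_0\lesssim\eps^{-1/2}\|a\|_2^2\qquad\text{if }\|a\|_2\le\eps^{1/2}.
\end{equation}
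Let $\mathcal Z$ be the set of pairs $(U,f)$ with $\|U-U_*\|_{W^{2,2}}\le r_0$ and $\|f\|_0\le\eps^{7/5}$. Given such a pair, form $A^0$ from $U$, take $a$ from Theorem \ref{T:param}, and put
\[
\tilde f=-\cR(A^0)-\cK f-N(a),\qquad\tilde U=U-\cD'(U_*)^{-1}\Pi\,\mathcal E(a).
\]
By Theorem \ref{T:error}, Theorem \ref{T:param} and \eqref{E:N}, we have $\|\tilde f\|_0\lesssim\eps^{3/2}$. By Theorem \ref{T:error}, Lemma \ref{L:feedback}, \eqref{E:Pi} and \eqref{E:N},
\[
\|\Pi\,\mathcal E(a)-\cD(U)\|_{L^2}\lesssim\eps^{1/6}+\eps^{-4/3+7/5}+\eps^{-5/2+14/5}\lesssim\eps^{1/15}.
\]
The map $\cD$ is smooth and does not depend on $\eps$. We fix $r_0$ so small that $U-\cD'(U_*)^{-1}\cD(U)$ lies within $r_0/2$ of $U_*$. Then, for small $\eps$, the map $(U,f)\mapsto(\tilde U,\tilde f)$ sends $\mathcal Z$ to itself.

We check that it is weakly continuous, for fixed $\eps$. Let $(U_i,f_i)$ converge weakly to $(U,f)$. The corresponding functions $u_j(s)$ converge uniformly, in $C^1_{loc}$, and weakly in $W^{2,2}_{loc}$. Let $\mathcal C$ be the union of the center curves for $U$, and work in the singular gauge. Locally off $\mathcal C$, the connections $A^0_i$ converge uniformly and weakly in $W^{1,2}$. The forms $\zeta Z_X$ converge boundedly almost everywhere.

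By Theorem \ref{T:inner}, a subsequence of the forms $a_{in,i}$ converges weakly in $W^{2,2}_{loc}(D\setminus\mathcal C)$, and the multipliers converge weakly in $\cW_0$ to a multiplier. The limit form is orthogonal, vanishes on $\partial D$, has finite norm $\|\cdot\|_1$, and solves the limit equation off $\mathcal C$. As $\mathcal C$ has codimension four, it has zero capacity. So the limit is the unique solution given by Theorem \ref{T:inner} for $(U,f)$. By the formulae in the proof of Theorem \ref{T:param} and Rellich's theorem, the forms $\cR(A^0)$, $La$, $\cK f$ and $N(a)$ converge as distributions off $\mathcal C\cup\cS$. They are bounded in $\cW_0$, so they converge weakly there, and their projections converge weakly in $L^2$.

The set $\mathcal Z$ is convex, and it is compact and metrizable in the weak topology. The Schauder-Tychonoff theorem gives a fixed point. There $\tilde f=f$ says that $\mathcal E(a)=M$, and $\tilde U=U$ says that $\Pi M=0$. By \eqref{E:M}, we have found $U$ and $a$ with
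\begin{equation}\label{E:solved}
\mathcal E(a)=0,\qquad\|a\|_2\lesssim\eps^{7/5}.
\end{equation}

\emph{Step 2: the Yang-Mills equation.} Put $A=A^0+a$ and $\psi=d_{A^0}^*a$. Away from $\cS$ and the four ends, in our local gauges, $A\in W^{1,2}\cap L^{10}$, $F_A\in L^{10/3}$ and $\psi\in W^{1,2}$. Test the equation $d_A^*F_A+d_A\psi=0$ with $d_A\upsilon$. Since $\langle F_A,[F_A,\upsilon]\rangle=0$, we get $d_A^*d_A\psi=0$, and so $|\psi|$ is subharmonic. It vanishes on $\partial\B$. It lies in $L^2(\B)$, so by the mean value inequality it is $O(|x-o|^{-5/2})$ at each singular point $o$. Hence $\psi=0$. By Lemma \ref{L:reg} of Appendix \ref{A:coulomb}, $A$ is a smooth solution off the singular points.

At each singular point $\sigma\rho^{-1/2}\to0$, so by \eqref{E:sob} the rescalings of $a$ and $\nabla a$ tend to zero in $L^{10}_{loc}$ and $L^{10/3}_{loc}$. At an end of $I_j$, the function $u_j(s)$ has a limit and $\partial_su_j\to0$. So the rescalings of $A^0$ there converge uniformly on annuli, with bounded curvature, to the cone over a basic instanton. By Lemma \ref{L:cone}, $A$ has the second property of Definition \ref{D:conical} at all of its singular points. The first property follows from (ii) when $\eps$ is small.

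\emph{Step 3: the estimates.} The two arcs are the center curves, whose lengths tend to $1$. Statement (ii) follows from \eqref{E:solved} and \eqref{E:sob}.

For (iii), take $F'=F_{A^0}-F_B$ and $F''=F_A-F_{A^0}$. The bound for $F'$ follows from \eqref{E:F0} and \eqref{E:vol} with $\nu=8$, because $|\nabla t_j|\le C$. We have $|F''|\le C(|\nabla a|+|a|^2)$. If $\varrho\le\rho(x)/10$, then \eqref{E:sob} and H\"older's inequality give
\[
\varrho^{-1}\int_{\B_\varrho(x)\cap\B}|F''|^2\lesssim\eps^{-1}\|a\|_2^2 .
\]
For larger $\varrho$ the same bound holds, because $\|F''/\sigma\|_{L^2}\lesssim\|a\|_2$, and $\sigma^2\le C\varrho/\eps$ on the ball by \eqref{E:sigmarho}. The right hand side tends to zero.

For (i), the contribution of $A^0-B$ from the region where both $|v_j|\le2$ tends to zero by \eqref{E:S} and \eqref{E:vol}. Where $|v_j|\geq2$ we have, in the singular gauge,
\[
|S_j|\le\frac{C}{\lambda|Y-\xi|},\qquad|\nabla S_j|\le\frac{C}{\lambda^2|Y-\xi|^2}+\frac{Ch_j}{\sigma_j|Y-\xi|}.
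\]
As $dx\approx\lambda^4\,dt\,dY$, the integral of $|S_j|^{2p}+|\nabla S_j|^p$ over this region is $O(\eps^{4-2p})$. The arcs are removable for Sobolev functions. Finally, $a\to0$ in $L^4$ and $\nabla a\to0$ in $L^2$, and $\nabla_Ba=\nabla a-[A^0-B,a]$.

For (iv), the set $\{\frac13<t_1<\frac23,\ |v_1|>2\}$ has volume at most $C\eps^4$. The integral of $|F_{A^0}|^2$ over it is bounded below, and $F''\to0$ in $L^2$. Apply H\"older's inequality.
\end{proof}

\section{Application to Removability}\label{S:app}

\begin{theorem}\label{T:main}
There is an absolute constant $C_0$ with the following property. Let $K$ be a non-empty relatively closed subset of the unit ball of $\R^5$, and let $E>0$. Then there is a weak $SU(2)$ solution $A$ on the ball, lying in $W^{1,p}\cap L^{2p}$ for all $p<2$, such that
\begin{itemize}
\item[(a)] $\int|F_A|^2<E$ and $\|F_A\|_{X^2}\le C_0$;
\item[(b)] $F_A\notin L^p(O)$ whenever $p>2$ and $O$ is an open set meeting $K$;
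\item[(c)] $K\subset\Sing A$, and $\Sing A\setminus K$ is discrete.
\end{itemize}
\end{theorem}

\begin{proof}
We construct forms $A_j$ on a decreasing sequence of balls about the origin, of radii between $2$ and $3$. Each $A_j$ will lie in $W^{1,p}\cap L^{2p}$ for all $p<2$, and will be regular off a finite set $\cS_j$. Two gauges which make $A_j$ smooth differ by a smooth transformation, so these gauges define a smooth connection on a bundle over the complement of $\cS_j$. It will be a conical solution. Then \eqref{E:weak} holds off $\cS_j$, and it holds across $\cS_j$ by a cutoff argument, since $F_{A_j}\in L^2$.

Let $A_0$ be the pull-back by $(z,y)\mapsto y$ of an instanton in the regular gauge. We take its size so large that on $\B_3(0)$ its energy is less than $E/4$ and $\|F_{A_0}\|_{X^2}\le1$. It satisfies \eqref{E:rank}. Choose points $x_j'\in K$ whose set of limit points is the closure of $K$.

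Given $A_{j-1}$, shrink the ball slightly so that no singular point lies on its boundary. Choose a regular point $x_j$, within $2^{-j}$ of $x_j'$, at which \eqref{E:rank} holds. Apply Theorem \ref{T:glue} there, with $\ell_j\le10^{-j}$ and $D_j=\B_{3\ell_j}(x_j)$, and put $A_j=A_{j-1}+\alpha$. The transformations $\bar v/|v|$ are of class $W^{1,2}$, so $A_j$ is regular off a finite set in the sense of Section \ref{S:intro}. Write $F_j=F_{A_j}$, and let $E_j>0$ be given. Taking first $\ell_j$ and then $\eps$ small, we can arrange the following.
\begin{enumerate}
\item $\|F_j-F_{j-1}\|_{L^2}\le E_j$, and $\alpha$ has norm at most $2^{-j}$ in $W^{1,p}\cap L^{2p}$ for $p=2-1/j$.
\item $\|\alpha\|_{L^{10}}+\|F_j-F_{j-1}\|_{L^{10/3}}\le2^{-j}$ on the set of points of $\B_1(0)$ at distance at least $1/j$ from $D_j\cup\cS_{j-1}$.
\item $\int_{D_j}|F_j|^{2+1/j}>j$.
\item $\|F_j\|_{X^2}\le\max\big(\|F_{j-1}\|_{X^2},C_1^{1/2}\big)+2^{-j}$.
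\end{enumerate}
Only the last of these needs an explanation. We use (iii). On a ball which misses $D_j$, $F'$ vanishes. On a ball of radius $\varrho\geq\ell_j^{1/2}$, we have $\varrho^{-1}\int|F'|^2\le C_1\ell_j^{1/2}$. A smaller ball which meets $D_j$ lies in a neighborhood of $x_j$ where $F_{j-1}$ is bounded. On it $\varrho^{-1}\int|F_{j-1}|^2=O(\ell_j^2)$, while $\varrho^{-1}\int|F'|^2\le C_1$.

By Fatou's lemma, the inequality in (3) defines an open subset of $L^2$. We choose the numbers $E_j$ inductively, so small that $\sum E_j<\frac12E^{1/2}$ and that the limit of the $F_j$ satisfies every one of the inequalities (3).

By (1), the $A_j$ converge to a form $A$ in $W^{1,p}\cap L^{2p}$ for every $p<2$, and $F_j\to F_A$ in $L^2$. So $A$ satisfies \eqref{E:weak}, and (a) follows from (1) and (4). An open set $O$ which meets $K$ contains infinitely many $D_j$. If $F_A\in L^p(O)$ with $p>2$, then the integrals of $|F_A|^{2+1/j}$ over these balls are bounded for large $j$, contrary to (3). This proves (b). Since $|F_A|$ is gauge invariant, $K\subset\Sing A$.

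The balls $D_j$ accumulate only on the closure of $K$. So $\bigcup\cS_j$ is locally finite in $\B_1(0)\setminus K$. Let $x$ lie neither in $K$ nor in $\bigcup\cS_j$. For large $i$, (2) applies on a fixed ball about $x$ for all $j>i$. In a gauge in which $A_i$ is smooth near $x$, we get $A\in L^{10}$ and $F_A\in L^{10/3}$. By Lemma \ref{L:reg}, $x$ is regular. This proves (c).
\end{proof}

\begin{corollary}\label{C:main}
Let $n\geq5$ and let $\mathfrak g$ be non-abelian. On the unit ball of $\R^n$ there are weak solutions of each of the following two kinds, with arbitrarily small energy and with $\|F_A\|_{X^2}\le C(n,G)$:
\begin{itemize}
\item[(1)] solutions with no regular point;
\item[(2)] admissible solutions whose singular set is rectifiable and contains an $(n-4)$-dimensional disk through the center.
\end{itemize}
\end{corollary}

\begin{proof}
For $n=5$ and $G=SU(2)$, let $K$ be the whole ball in case (1), and a diameter in case (2). In the second case the singular set is the union of the diameter and a countable set. For larger $n$, pull back by the projection to $\R^5$. Fubini's theorem gives \eqref{E:weak}, the Morrey bound, and property (b). For general $G$, compose with a homomorphism $SU(2)\to G$ whose differential is injective. The equation is preserved, because the orthogonal complement of $\mathfrak{su}(2)$ in $\mathfrak g$ is invariant under $\mathfrak{su}(2)$.
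\end{proof}

\begin{remark}
In \cite{TT} and \cite{SU} the connection is smooth on the product bundle off a closed set of finite $\mathcal H^{n-4}$ measure. The examples in (2) can be put in this form. Add to $K$ all the arcs of Theorem \ref{T:glue}. The result is a closed set of finite length, and off it $A$ is locally in $L^{10}$. The gauge transformations of Lemma \ref{L:reg} are then continuous. So the bundle which they define is trivial off this set, and we may use a smooth trivialization.

If the potential in \cite{SU} has a critical point at $\Phi=0$, then $(A,0)$ solves the Yang-Mills-Higgs system. Hence stationarity cannot be dropped from \cite[Theorem 1.1]{TT} or from \cite[Theorem 11]{SU}. Nor can the smallness of $\|F_A\|_{X^2}$ in \cite[Corollary 4]{SU} be replaced by a bound on this norm together with small energy.
\end{remark}

The solution in Theorem \ref{T:main} is a strong limit of connections with finitely many singular points, like the weak connections of Petrache and Rivi\`ere \cite{PR}. With a larger group we can stay within the classical Sobolev space.

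\begin{theorem}\label{T:sp2}
Theorem \ref{T:main} and Corollary \ref{C:main} hold for $G=Sp(2)$, with $A\in W^{1,2}\cap L^4$.
\end{theorem}

\begin{proof}
We build two sequences $A_j$ and $A_j'$ as in the proof of Theorem \ref{T:main}, with the same $x_j$, $\ell_j$ and $\eps$ at each step. This is possible because \eqref{E:rank} holds on open dense sets. For $A_j'$ we use the mirror image of the construction, as in Appendix \ref{A:sp2}. Proposition \ref{P:sp2} gives, inductively, forms $\tilde A_j$ which are gauge equivalent to $A_j\oplus A_j'$, such that $\tilde\alpha_j=\tilde A_j-\tilde A_{j-1}$ satisfies
\[
\int|\tilde\alpha_j|^4+|\nabla_{\tilde A_{j-1}}\tilde\alpha_j|^2\le C\ell_j .
\]
Since $\ell_j\le10^{-j}$, the $\tilde A_j$ converge in $L^4$, and then also in $W^{1,2}$. The limit $\tilde A$ is a weak solution with $|F_{\tilde A}|^2=|F_A|^2+|F_{A'}|^2$. This gives (a) and (b). Near a point outside $K$ the gauge is changed only finitely many times, which gives (c). The corollary follows as before.
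\end{proof}

\appendix

\section{The Balancing Equation}\label{A:ode}

The non-zero solutions of $f''+12f^3=0$ are periodic and change sign, and the equation is invariant under $f(t)\mapsto cf(ct)$. So \eqref{E:profile} has a solution $f_0$ which is positive on $(0,1)$ and has simple zeros at the ends.

\begin{proposition}\label{P:ode}
Suppose that \eqref{E:rank} holds at $x_0$. There is a unit quaternion $e$ such that, for all small $\ell>0$, the operator \eqref{E:D} has a zero $U_*$ with $\cD'(U_*)$ invertible, and both components of $U_*$ tend to $(0,f_0e)$ in $W^{2,2}$ as $\ell\to0$.
\end{proposition}

\begin{proof}
We take $\Xi_j=0$. The remaining equations say that $Q=(Q_1,Q_2)$ is a critical point of $\int_0^1(2|Q'|^2-\cU)\,dt$ on $W_0^{1,2}$. The three components of $\omega_1$ are orthogonal and have squared norm $8$. The rotation defined by a unit quaternion $g$ has trace $4(\operatorname{Re}g)^2-1$. So the first term of \eqref{E:U} is
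\[
8\big(4\langle Q_1,Q_2\rangle^2-|Q_1|^2|Q_2|^2\big).
\]
In the second term, $F_B(t,0)=\ell^2F+O(\ell^3)$, where $F$ is the curvature at $x_0$ before the dilation.

For $\ell=0$ the equations are
\[
-Q_1''=16\langle Q_1,Q_2\rangle Q_2-4|Q_2|^2Q_1
\]
and the same with the indices exchanged. They have the three-sphere of solutions $Q_1=Q_2=f_0e$, $|e|=1$. Linearize at $e=1$. The sum and the difference of the real parts of the two variations, and the sum and the difference of their imaginary parts, satisfy
\[
-\phi''=cf_0^2\phi\qquad\text{with}\quad c=36,\ -12,\ 12,\ -20,
\]
in this order. There is no Dirichlet solution for $c<0$. For $c=36$, the solutions vanishing at $0$ are multiples of $f_0+tf_0'$, which does not vanish at $1$. For $c=12$ they are multiples of $f_0$. So the kernel is the tangent space of the sphere, which is therefore a nondegenerate critical manifold.

By the Lyapunov-Schmidt reduction \cite[Chapter 2]{AM}, for small $\ell$ the nearby critical points correspond to those of a function on $S^3$, and the two Hessians have isomorphic kernels. In $C^2(S^3)$ this function equals
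\[
\text{const}-\ell^2\Big(\int_0^1f_0^2\Big)\langle F,\bar e(\omega_1+\omega_2)e\rangle+O(\ell^3),
\]
and
\[
\langle F,\bar e(\omega_1+\omega_2)e\rangle=-4\big(\langle F_{23},\bar eie\rangle+\langle F_{31},\bar eje\rangle+\langle F_{12},\bar eke\rangle\big).
\]
It is enough to show that this quadratic form in $e$ has a simple eigenvalue, since an eigenvector is then a nondegenerate critical point on $S^3$. Multiply $e$ on both sides by unit quaternions, and change the overall sign if necessary. By the singular value decomposition, the expression in parentheses becomes
\[
c_1\langle i,\bar eie\rangle+c_2\langle j,\bar eje\rangle+c_3\langle k,\bar eke\rangle,\qquad c_a\geq0 .
\]
By \eqref{E:rank}, at most one $c_a$ is zero. The eigenvalues are $c_1+c_2+c_3$ and the three numbers obtained from it by changing two signs. The first is simple.
\end{proof}

\section{Coulomb Gauges}\label{A:coulomb}

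\begin{lemma}\label{L:reg}
Let $A$ be a weak solution on a ball of $\R^5$ with $A\in L^{10}$ and $F_A\in L^{10/3}$. Near each point, a gauge transformation of class $W^{1,10}$ makes $A$ real analytic. The curvature and its covariant derivatives have interior bounds which depend only on these two norms.
\end{lemma}

\begin{proof}
Both norms become small when we dilate a small ball to unit size. The map $(\upsilon,A)\mapsto d^*(g^{-1}dg+g^{-1}Ag)$, with $g=\exp\upsilon$, is smooth from $W_0^{1,10}\times L^{10}$ to $W^{-1,10}$. Its derivative in $\upsilon$ at the origin is the Dirichlet Laplacian. So the implicit function theorem gives a gauge with $d^*A=0$, as in \cite[Appendix C]{SU}. As $dA=F_A-A\wedge A$, we get $A\in W^{1,10/3}_{loc}$. The equation now gives $|\Delta A|\le C(|A||\nabla A|+|A|^3)\in L^{5/2}_{loc}$. Hence $A\in W^{1,5}_{loc}$, and iteration gives smoothness, with bounds. Smooth solutions of analytic elliptic systems are analytic \cite[Section 6.7]{Mo}.
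\end{proof}

\begin{lemma}\label{L:cone}
Let $A$ be a smooth $SU(2)$ solution on a punctured ball. Suppose that its rescalings about the puncture converge in $L^{10}$ on annuli, in suitable gauges, to the radial pull-back $A_o$ of a smooth irreducible connection on $S^4$. Suppose also that their curvatures are bounded in $L^{10/3}$ on annuli. Then $|\nabla^i(A-A_o)|=o(|x|^{-1-i})$ for all $i$, in one gauge near the puncture.
\end{lemma}

\begin{proof}
By Lemma \ref{L:reg} and Uhlenbeck's compactness theorem \cite{Uh}, any sequence of rescalings has a subsequence which converges smoothly on annuli after gauge transformations. These transformations are bounded in $W^{1,10}$, so the limit is equivalent to $A_o$. Thus each annulus $2^{-j-1}<|x|<2^{-j+1}$ has a gauge in which the rescaling of $A-A_o$ tends to zero smoothly as $j\to\infty$. The stabilizer of $A_o$ is $\{\pm1\}$. So the transition functions between consecutive gauges, after rescaling and changes of sign, tend smoothly to $1$. Cutting off their logarithms patches the gauges together.
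\end{proof}

\section{A Gauge for $Sp(2)$}\label{A:sp2}

The reflection $y\mapsto\bar y$ about $x_0$ preserves \eqref{E:rank} and fixes the four new singular points of Theorem \ref{T:glue}. If we reflect a conical solution, apply the theorem, and reflect back, we obtain the \emph{mirror image} of the construction. It has the same form, with $Y_j$ replaced by $\bar Y_j$.

\begin{proposition}\label{P:sp2}
Let $A$ be obtained from $B$ by Theorem \ref{T:glue}, and let $A'$ be obtained from $B'$ by the mirror image, with the same $x_0$, $\ell$ and $\eps$. If $\eps$ is small, there is an $Sp(2)$ gauge transformation $g\in W^{1,2}$, equal to $1$ outside $D$, such that $\tilde\alpha=g^*(A\oplus A')-B\oplus B'$ satisfies
\[
\int_{\B}|\tilde\alpha|^4+|\nabla_{B\oplus B'}\tilde\alpha|^2\le C\ell
\]
with an absolute constant $C$.
\end{proposition}

\begin{proof}
The integral scales like a length, so we work in the dilated picture. Near each string, the transformation from the singular to the regular gauge is
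\[
T=\diag\Big(\frac{\bar q}{|q|},\frac{\bar q'}{|q'|}\Big)\,\diag\Big(\frac{Y-\xi}{|Y-\xi|},\frac{\bar Y-\xi'}{|\bar Y-\xi'|}\Big).
\]
Fix an absolute constant $R_0$ so large that $|v|,|v'|\le1$ for $|Y|\geq R_0$. On $R_0\le|Y|\le2R_0$ we deform $T$ to the identity in three stages. First we shrink $\xi$ and $\xi'$ to zero. Next we contract the first factor of $T$, which stays close to a constant. What remains is $\diag(\hat Y,1)\diag(1,\hat Y^{-1})$, with $\hat Y=Y/|Y|$. Conjugating the last matrix by real rotations deforms it to $\diag(\hat Y^{-1},1)$, and the product to $1$. This homotopy depends smoothly on $(u,u')$, with absolute bounds.

Let $g$ equal $T$ for $|Y|\le R_0$, run through the homotopy as $|Y|$ increases to $2R_0$, and equal $1$ elsewhere. By \eqref{E:S}, in both of its gauges, the form $\tilde\alpha^0=g^*(A^0\oplus A'^0)-B\oplus B'$ satisfies
\[
|\tilde\alpha^0|\le C\sum_jm_j\rho_j^{-1},\qquad|\nabla\tilde\alpha^0|\le C\sum_jm_j\big(\rho_j^{-2}+h_j\sigma_j^{-1}\big)
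\]
on all of $D$. By \eqref{E:vol} and \eqref{E:h}, its contribution to the integral is at most an absolute constant. The remaining part of $\tilde\alpha$ is $g^{-1}(a\oplus a')g$. Its covariant derivative is bounded by a constant times $|\nabla a|+|\nabla a'|+\rho^{-1}(|a|+|a'|)$. By \eqref{E:solved} and \eqref{E:sob}, its contribution tends to zero with $\eps$.
\end{proof}

\end{document}
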